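\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}^{\times}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Second moment of $\GL(n+1)\times\GL(n)$ $L$--functions]{Asymptotics for the second moment of $\GL(n+1)\times\GL(n)$ $L$--functions}
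\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F66, 11M41; Secondary 11F55, 37A17.}
\keywords{Moments, Rankin--Selberg $L$-functions, non-vanishing, unipotent flows.}

\begin{abstract}
Fix a Hecke--Maass cusp form $\pi$ for $\SL(3,\Z)$ and a weight $k\geq 3$, and let $q$ run over the primes. We establish the asymptotic formula
\[
\frac{2}{q-1}\sum_{\substack{\psi (q),\ \psi\neq 1\\ \psi(-1)=(-1)^k}}\ \sideset{}{^h}\sum_{f\in H_k^\star(q,\psi)}|L(1/2,\pi\times f)|^2=A\log q+B+O(q^{-\delta})
\]
with explicit constants $A>0$ and $B$. There is no average over $q$ or along the critical line. We prove the corresponding formula for $\GL(n+1)\times\GL(n)$ for every $n\geq 2$, with two fixed cusp forms on $\GL(n+1)$ and the average taken over $\GL(n)$. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Much of our knowledge of central $L$-values comes from averaging. For a family $\mathcal F$ of automorphic forms one would like to evaluate
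\[
\sum_{F\in\mathcal F}|L(1/2,F)|^{2}
\]
with an error that saves a power of $|\mathcal F|$. The recipe of \cite{CFKRS} predicts the answer. Proving it is usually much harder than proving an upper bound of Lindel\"of strength. For an upper bound one may cut both copies of the $L$-function at the square root of the conductor. For an asymptotic formula one must also treat the \emph{unbalanced} terms, in which one copy is long and the other short.

This paper concerns the family $L(s,\pi\times\sigma)$, where $\pi$ is fixed on $\GL(n+1)$ and $\sigma$ runs over forms on $\GL(n)$ of prime conductor $q$. For $n=1$, $\sigma$ is a Dirichlet character. If $\pi$ is an Eisenstein series we then have the fourth moment of Dirichlet $L$-functions, where a power saving is due to Young \cite{Y11}. For cuspidal $\pi$ the problem was solved by Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c \cite{BFKMM} together with Kowalski, Michel and Sawin \cite{KMS}, whose bound for bilinear forms in Kloosterman sums deals with the unbalanced terms. See \cite{BM,MQW} for composite moduli.

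For $n=2$ and Eisenstein $\pi$ we have the sixth moment of newforms on $\Gamma_1(q)$. It was bounded by Djankovi\'c \cite{Dj} and Stucky \cite{St}. Chandee and Li \cite{CL} evaluated it after inserting an integral along the critical line, which suppresses the unbalanced terms. For cuspidal $\pi$, Young \cite{Y13} and Qi \cite{Qi} obtained upper bounds in the spectral aspect. Kumar, Mallesham and Panigrahy \cite{KMP} obtained an upper bound of Lindel\"of strength at level $M_1M_2$, with nebentypus modulo $M_1$ and $M_2\le M_1^{1+\epsilon}$. They name asymptotic formulae as the wider aim, and their paper was our starting point.

In general rank, Jana--Nunes \cite{JN} and Yang \cite{Ya} evaluate the second moment on $\GL(n+1)\times\GL(n)$ when the average is over the \emph{larger} group. For $\GL(n)\times\GL(n)$ see \cite{Bl,Jana,DJN}. For the average over the smaller group, Diaconu, Garrett and Goldfeld \cite{DGG} found a spectral identity, again with an integral along the critical line. Nelson and Venkatesh \cite{NV} used Ratner's theorem to average Gan--Gross--Prasad periods over the smaller group, on compact quotients and without a rate. We know of no earlier asymptotic formula for our family at the central point for any $n\geq2$. We prove one for all $n\geq 2$.

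We state the case $n=2$ first. Write $H_k^\star(q,\psi)$ for the normalized newforms of weight $k$, level $q$ and nebentypus $\psi$. The superscript $h$ denotes the weight $\Gamma(k-1)(4\pi)^{1-k}\|f\|^{-2}$, with the Petersson norm on $\Gamma_0(q)\backslash\mathbb H$. Put
\[
\mathcal S_{\pi_1,\pi_2}(q)=\frac{2}{q-1}\sum_{\substack{\psi (q),\ \psi\neq 1\\ \psi(-1)=(-1)^k}}\ \sideset{}{^h}\sum_{f\in H_k^\star(q,\psi)}L(1/2,\pi_1\times f)\overline{L(1/2,\pi_2\times f)}.
\]
Let $\Gamma_{\pi}(s)=\prod_{j=1}^3\Gamma_{\mathbb C}(s+\frac{k-1}{2}+\mu_j)$ be the gamma factor of $L(s,\pi\times f)$, where $\prod_j\Gamma_\R(s+\mu_j)$ is that of $L(s,\pi)$. Define $a_\pi>0$ and $b_\pi$ by
\[
\frac{L(1+s,\pi\times\tilde\pi)}{\zeta(3+3s)}=\frac{a_\pi}{s}+b_\pi+O(s).
\]

\begin{theorem}\label{thm1}
There is an absolute constant $\delta>0$ with the following property. Fix $k\geq3$ and Hecke--Maass cusp forms $\pi$ and $\pi_1\not\cong\pi_2$ for $\SL(3,\Z)$. Then, for primes $q$,
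\begin{align*}
\mathcal S_{\pi,\pi}(q)&=3a_\pi\log q+2a_\pi\,\mathrm{Re}\,\frac{\Gamma_\pi'}{\Gamma_\pi}(1/2)+2b_\pi+O(q^{-\delta}),\\
\mathcal S_{\pi_1,\pi_2}(q)&=\frac{L(1,\pi_1\times\tilde\pi_2)}{\zeta(3)}+\frac{\Gamma_{\tilde\pi_1}(1/2)\Gamma_{\pi_2}(1/2)}{\Gamma_{\pi_1}(1/2)\Gamma_{\tilde\pi_2}(1/2)}\,\frac{L(1,\tilde\pi_1\times\pi_2)}{\zeta(3)}+O(q^{-\delta}).
\end{align*}
\end{theorem}

Now let $n\geq2$. Let $\pi_1,\pi_2$ be cuspidal automorphic representations of $\GL(n+1)$ over $\Q$, with central characters $\omega_1,\omega_2$ of finite order. Let $S$ be a finite set of places containing $\infty$ and the primes at which they ramify. For a prime $q\notin S$, let $\mathcal F(q)$ consist of the cuspidal representations $\sigma$ of $\GL(n)$ such that $\sigma$ is unramified outside $S\cup\{q\}$, its central character has finite order, and both $\sigma_q$ and the central character of $\sigma_q$ have conductor $q$.

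We fix smooth Whittaker functions $W_{i,v}$ of $\pi_{i,v}$ for $v\in S$, which are $\mathrm O(n)$-finite at $\infty$. They determine a weight $\mathcal H(\sigma)$, defined in \eqref{weight}, which depends only on the components of $\sigma$ at $S$ and takes over the role of $k$. They also determine
\begin{equation}\label{Ddef}
\cD(s)=\frac{L^S(1+s,\pi_1\times\tilde\pi_2)}{L^S((n+1)(1+s),\omega_1\overline{\omega}_2)}\prod_{v\in S}\cD_v(s),
\end{equation}
whose local factors \eqref{Dv} are holomorphic near $s=0$. Let $\widetilde\cD(s)$ be the same function for the contragredient data. To exclude the continuous spectrum we impose a supercuspidal condition at one fixed prime; it is defined in Section~\ref{sec:aut}.

\begin{theorem}\label{thm2}
There is $\delta=\delta(n)>0$ with the following property. Suppose that $W_{1,\ell}$ is $\GL(n)$-cuspidal for some prime $\ell\in S$. Then, for primes $q\notin S$,
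\[
\frac1{q^n}\sum_{\sigma\in\mathcal F(q)}\frac{\Lambda(\frac12,\pi_1\times\sigma)\overline{\Lambda(\frac12,\pi_2\times\sigma)}}{L^S(1,\sigma,\Ad)}\,\mathcal H(\sigma)
=\Res_{s=0}\frac{q^{(n+1)s/2}}{s}\big(\cD(s)+\varepsilon_q\widetilde\cD(s)\big)+O(q^{-\delta}),
\]
where $\Lambda$ is the product of the local $L$-factors over all places and $\varepsilon_q=\omega_{1,q}(q)\overline{\omega_{2,q}(q)}$.
\end{theorem}

The main term has the form $A\log q+B$ if $\pi_1\cong\pi_2$, and equals $\cD(0)+\varepsilon_q\widetilde\cD(0)$ otherwise. No bound towards the Ramanujan conjecture is assumed.

\begin{corollary}\label{cor}
Given $\pi_1$ and $\pi_2$, there is an integer $M_0$ such that for every sufficiently large prime $q$ some cuspidal representation $\sigma$ of $\GL(n)$, of conductor $qM$ with $M\mid M_0$, satisfies
\[
L(1/2,\pi_1\times\sigma)\,L(1/2,\pi_2\times\sigma)\neq0 .
\]
\end{corollary}

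The main new step is Lemma~\ref{lem:key}, which bounds the unbalanced terms. Each such term is the integral of a fixed function over a closed $\SL_n(\R)$-orbit in $X\times X$, where $X$ is a fixed quotient of $\GL_{n+1}$. We find two points of the orbit that are close in the second factor and much closer in the first. Moving both by the same element of $\SL_n(\R)$ separates them in the second factor only. Hence the orbit is almost invariant under a unipotent element acting on that factor alone, and this forces cancellation. The shearing principle is Ratner's \cite{Ra}, and its effective use through the spectral gap is due to Einsiedler, Margulis and Venkatesh \cite{EMV}. Their theorem assumes a finite centralizer and does not apply to our orbits, so we argue directly. The method gives nothing for $n=1$, where $\SL_n$ is trivial.

The exponent $\delta$ is effective but small, and we have not computed it. We do not treat non-cuspidal $\pi$, nor the family of \cite{KMP} with $M_2$ growing.

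\section{Preliminaries}

\subsection{Notation}
The letters $c$ and $C$ denote small and large positive constants that depend only on $n$ and may change from line to line. Implied constants never depend on $q$, which we take to be large.

Let $G=\GL_{n+1}$, and let $H=\GL_n$ be embedded in its upper left corner. Let $N\subset H$ be the upper triangular unipotent subgroup. We write $e_1,\dots,e_n$ for the standard column vectors, and
\[
u(x)=\begin{pmatrix}1_n&x\\0&1\end{pmatrix},\qquad z_y=y^{-1}1_n\in H(\R)\quad(y>0),\qquad g^\iota={}^tg^{-1}.
\]
Thus $z_y^{-1}u(x)z_y=u(yx)$. Let $U$ be the group of the $u(x)$, and let $\ee=\prod\ee_v$ be the standard character of $\A/\Q$.

A superscript $1$ indicates the condition $|\det|=1$. We give $[H]=H(\Q)\backslash H(\A)^1$ volume one, and $H(\A)=H(\A)^1\times\{z_y\}$ the measure $\mathrm dh\dx y$. We factor this measure so that each $H(\Z_p)$ has volume one, and split the measure on $H(\R)=H(\R)^1\times\{z_y\}$ in the same way. Unipotent groups carry their standard measures. Functions on $[H]$ are extended to be invariant under the $z_y$.

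\subsection{Spectral gap}
For $g\in\SL_r(\R)$ let $\|g\|$ be the largest absolute value of an entry of $g$ or $g^{-1}$. For a function $F$ on a quotient of $\SL_r(\R)$ put $(gF)(x)=F(xg)$. Let $\|F\|_d$ be the sum of the sup norms of its derivatives of order at most $d$, with respect to a fixed basis of the Lie algebra.

\begin{lemma}\label{lem:gap}
There is $d\geq n+1$, depending only on $n$, such that the following holds for $r\in\{n,n+1\}$. For every congruence subgroup $\Gamma\subset\SL_r(\Z)$, all smooth $F_1,F_2$ on the probability space $\Gamma\backslash\SL_r(\R)$, and all $g\in \SL_r(\R)$,
\[
\int (gF_1)\overline{F_2}=\int F_1\int\overline{F_2}+O\big(\|g\|^{-c}\|F_1\|_d\|F_2\|_d\big).
\]
The implied constant is independent of $\Gamma$.
\end{lemma}

\begin{proof}
This follows from Selberg's eigenvalue bound for $r=2$ and property (T) for $r\geq3$, together with \cite{CHH}. See \cite[\S6]{EMV}.
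\end{proof}

We fix this $d$. Note that $\|gF\|_d\ll\|g\|^C\|F\|_d$ and $\|F_1F_2\|_d\ll\|F_1\|_d\|F_2\|_d$.

\subsection{The adjoint representation}
Give $\mathfrak g=\mathfrak{sl}_{n+1}(\R)$ the Euclidean norm $|\cdot|$. Under $\SL_n(\R)$ it decomposes as $\mathfrak z\oplus\mathfrak r$, where $\mathfrak z$ is the line of invariant vectors and $\mathfrak r=\mathfrak{sl}_n\oplus\R^n\oplus(\R^n)^*$. Let $w_{\mathfrak r}$ denote the component of $w$ in $\mathfrak r$. In $\SL_n(\R)$ put
\[
a_T=\diag(T^{-1},1,\dots,1,T),\qquad v_t=\exp(tE_{1n}).
\]
The eigenvalues of $\Ad(a_T^{-1})$ on $\mathfrak g$ are $T^j$ with $|j|\le2$; we call $j$ the weight. The weight $2$ space is $\R E_{1n}$. Let $\mathfrak n$ be the sum of the spaces of weights $1$ and $2$. Every $\nu\in\mathfrak n$ commutes with $v_t$ and satisfies $\nu^3=0$. Also $E_{1,n+1}\in\mathfrak n$.

\begin{lemma}\label{lem:expand}
There is a finite set $\mathcal G\subset\SL_n(\R)$ with the following property. If $w\in\mathfrak g$ is sufficiently small and $w_{\mathfrak r}\ne0$, then there are $g_0\in\mathcal G$ and a power of two $1\le T\ll|w_{\mathfrak r}|^{-1}$ such that
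\[
\Ad(g_0a_T)^{-1}w=\nu+O(|w|),\qquad \nu\in\mathfrak n,\quad 1\le|\nu|\le4.
\]
\end{lemma}

\begin{proof}
The vectors of $\mathfrak r$ all of whose $\SL_n(\R)$-conjugates have zero component in $\mathfrak n$ form a subrepresentation with no positive weights. Its weights are symmetric about $0$, so $a_T$ acts trivially on it, and hence so does $\SL_n(\R)$. Therefore it is zero. As $\mathfrak r$ has finite dimension, there is a finite set $\mathcal G$ such that for every $w$ the $\mathfrak n$-component $w_1+w_2$ of some $\Ad(g_0^{-1})w$, $g_0\in\mathcal G$, has norm $\gg|w_{\mathfrak r}|$. Here $w_j$ has weight $j$.

Put $\nu=Tw_1+T^2w_2$. Its norm is less than $1$ at $T=1$, is $\gg T|w_{\mathfrak r}|$, and grows by a factor of at most $4$ when $T$ is doubled. Take the first $T$ with $|\nu|\geq1$. The components of weight $\le0$ remain $O(|w|)$.
\end{proof}

For $\nu$ as in the lemma and an integer $B\geq1$, put
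\[
M_{\nu,B}F=\frac1B\sum_{0\le j<B}\exp(j\nu)F .
\]
Since $\nu^3=0$, we have $\exp(j\nu)-\exp(-j\nu)=2j\nu$ and $1+|j|\ll\|\exp(j\nu)\|\ll(1+|j|)^2$. Let $F$ have mean zero on a congruence quotient of $\SL_{n+1}(\R)$, with $\|F\|_d\le1$. Lemma~\ref{lem:gap} then gives
\begin{equation}\label{avg}
\int|M_{\nu,B}F|^2\ll B^{-c},\qquad \big\||M_{\nu,B}F|^2\big\|_d\ll B^C.
\end{equation}

\subsection{Automorphic forms on $\GL(n+1)$ and $\GL(n)$}\label{sec:aut}
Let $\varphi_i\in\pi_i$ be the smooth cusp form with $\ee$-Whittaker function $W_i=\prod_vW_{i,v}$, where $W_{i,p}$ is spherical and $W_{i,p}(1)=1$ for $p\notin S$. The form $\tilde\varphi_i(g)=\varphi_i(g^\iota)$ lies in $\tilde\pi_i$. Its $\overline\ee$-Whittaker function is $\widetilde W_i(g)=W_i(w_0g^\iota)$, with $w_0$ the long Weyl element. A tilde on any other object means that it is formed from $\tilde\varphi_1,\tilde\varphi_2$. Representations $\sigma$ of $H$ are taken in their $\overline\ee$-Whittaker models. We use five standard facts.

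\smallskip
(W1) Restriction to $H(\Q_v)$ is injective on the Whittaker model of $\pi_{i,v}$. Its image contains every smooth $(N,\ee_v)$-equivariant function with compact support modulo $N(\Q_v)$. See \cite{BZ,JS}, and \cite{Ja,Ke} for $v=\infty$.

\smallskip
(W2) The integral $\int_{N(\Q_v)\backslash H(\Q_v)}|W_{i,v}|^2|\det|^s$ converges for $\mathrm{Re}\,s>-\epsilon$, for some $\epsilon>0$. Convergence at $s=0$ is in \cite[I, \S\S1,3]{JS}. It persists slightly to the left by the asymptotic expansion of Whittaker functions on the torus.

\smallskip
(W3) For cuspidal $\sigma$ and $\phi\in\sigma$ with Whittaker function $\prod W'_v$, the entire function $\int_{H(\Q)\backslash H(\A)}\varphi_i\phi|\det|^{s-1/2}$ is the product of the local integrals $\int_{N\backslash H}W_{i,v}W'_v|\det|^{s-1/2}$. Each local integral divided by $L_v(s,\pi_i\times\sigma)$ is entire, and the quotient is $1$ for normalized spherical data \cite{Co}. We write $Z(W_{i,v},W'_v)$ for its value at $s=1/2$, and use the same notation over $\Q_S=\prod_{v\in S}\Q_v$.

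\smallskip
(W4) If $W'_p$ is the normalized spherical vector for all $p\notin S\cup\{q\}$, then \cite[I, \S4]{JS}
\[
\|\phi\|^2=\frac{\zeta_q(n)}{\zeta_q(1)}\,L^{S\cup\{q\}}(1,\sigma,\Ad)\,\|W'_S\|^2\,\|W'_q\|^2 .
\]
Here $L(s,\sigma,\Ad)=L(s,\sigma\times\tilde\sigma)/\zeta(s)$. The norm $\|W'_q\|^2$ is the integral of $|W'_q|^2$ over $\GL_{n-1}(\Q_q)$ modulo its upper unipotent subgroup. The norm $\|W'_S\|^2$ is the same integral over $\Q_S$, multiplied by a positive constant depending only on $n$ and $S$.

\smallskip
(W5) A generic representation $\tau$ of $\GL_r(\Q_p)$ has a newvector $W^0$ with $W^0(1)=1$ \cite{JPSS}. For $\lambda\in\Z^r$ with $\lambda_r=0$, the value $W^0(p^\lambda)$ is $\delta_r^{1/2}(p^\lambda)s_\lambda(t_\tau)$ if $\lambda$ is a partition, and $0$ otherwise \cite{Ma,Mi}. Here $\delta_r$ is the modular character and $s_\lambda$ is the Schur polynomial. The vector $t_\tau$ lists the inverse roots of $L(s,\tau)^{-1}$, padded with zeros.

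\smallskip
The weight in Theorem~\ref{thm2} is
\begin{equation}\label{weight}
\mathcal H(\sigma)=\sum_{W'}Z(W_{1,S},W')\overline{Z(W_{2,S},W')},
\end{equation}
where $W'$ runs over an orthonormal basis of the Whittaker model of $\sigma_S$, adapted to the maximal compact subgroup. The sum is finite by admissibility. It is non-negative if $\varphi_1=\varphi_2$. The local factors in \eqref{Ddef} are
\begin{equation}\label{Dv}
\cD_p(s)=\int_{N(\Q_p)\backslash H(\Q_p)}W_{1,p}\overline{W_{2,p}}\,|\det|^s,\qquad
\cD_\infty(s)=\int_{N(\R)\backslash H(\R)^1}W_1^{(s)}\,\overline{W_2^{(\bar s)}},
\end{equation}
where $W_i^{(s)}(h)=\int_0^\infty W_{i,\infty}(hz_y)y^{-ns/2}\dx y$. By (W2) and Cauchy's inequality, $W_i^{(s)}$ is square integrable and all the $\cD_v$ are holomorphic for $\mathrm{Re}\,s>-\epsilon$.

Finally, we call $W_{1,\ell}$ \emph{$\GL(n)$-cuspidal} if it lies in the image of $\pi_{1,\ell}(\theta)$ for some $\theta\in C_c^\infty(H(\Q_\ell))$ satisfying $\int_{V}\theta(gvg')\dd v=0$, for all $g,g'$ and all unipotent radicals $V$ of proper parabolic subgroups of $H$. An example of such a $\theta$ is a supercuspidal matrix coefficient restricted to $|\det|=1$. Convolution by $\theta$ maps $L^2([H])$ into its cuspidal subspace.

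\section{Parseval's formula}

We begin by writing the moment as an inner product. Let $u_q=u(e_n/q)\in G(\Q_q)$, and define
\[
\Psi_i(h)=\int_0^\infty\varphi_i(hz_yu_q)\dx y,\qquad h\in[H].
\]
The integral converges and is $O(\log q)$; see \eqref{decay} below. Let $\Pi_0$ be the operator on $L^2([H])$ that averages over the scalars $\Z_q^\times\subset H(\Q_q)$.

\begin{lemma}\label{lem:parseval}
Let $\sigma\subset L^2([H])$ be cuspidal and unramified outside $S\cup\{q\}$, with central character ramified at $q$. Fix $W'\neq0$ in the Whittaker model of $\sigma_S$. Let $\phi$ run over an orthonormal basis of the vectors in $\sigma$ whose Whittaker function is $W'$ at $S$, arbitrary at $q$, and normalized spherical elsewhere. Then $\sum_\phi\langle\Psi_1,\bar\phi\rangle\overline{\langle\Psi_2,\bar\phi\rangle}$ vanishes unless $\sigma\in\mathcal F(q)$. In that case it equals
\[
\frac{q^n}{(q^n-1)^2}\cdot\frac{\Lambda(\frac12,\pi_1\times\sigma)\overline{\Lambda(\frac12,\pi_2\times\sigma)}}{\|\phi_0\|^2}\,Z(W_{1,S},W')\overline{Z(W_{2,S},W')},
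\]
where $\phi_0$ is the vector whose component at $q$ is the newvector. Moreover
\[
\|\phi_0\|^2=\frac{\zeta_q(n)}{\zeta_q(1)}L^S(1,\sigma,\Ad)\|W'\|^2.
\]
\end{lemma}

\begin{proof}
By (W3) only the place $q$ needs attention. If $h\in H(\Q_q)$ and $W_{i,q}(h)\ne0$, then the last row of $h$ is integral. For a row vector $\xi\in\F_q^n$ put
\[
W_{i,\xi}=q^{-n}\sum_{x\in\F_q^n}\ee_q(-\xi x/q)\,u(x/q)W_{i,q}.
\]
On $H(\Q_q)$ this is $W_{i,q}$ restricted to those $h$ whose last row is congruent to $\xi$. We have $u_qW_{i,q}=\sum_\xi\ee_q(\xi_n/q)W_{i,\xi}$.

Let $T_i(\mathbf 1_\xi)\in\sigma_q$ be the vector representing the smooth functional $Z(W_{i,\xi},\cdot)$. Extending linearly, we get an $H(\Z_q)$-equivariant map $T_i$ from functions on $\F_q^n$ to $\sigma_q$. The factor at $q$ in our sum is $\langle T_2E,T_1E\rangle$, where $E(\xi)=\ee_q(-\xi_n/q)$.

The vector $T_i(\mathbf 1_0)$ is spherical, hence zero. Let $\xi_0=(0,\dots,0,1)$. Then $T_i(\mathbf 1_{\xi_0})$ is fixed by the group $K_1(q)$ of matrices in $H(\Z_q)$ with last row congruent to $\xi_0$. So $T_i=0$ unless $\sigma_q$ has conductor $q$, and then $T_i(\mathbf 1_{\xi_0})$ is a multiple of the newvector $W^0$.

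In that case $\sigma_q$ is induced from one ramified and $n-1$ unramified characters. The group $K_1(q)$ has volume $(q^n-1)^{-1}$. By the Iwasawa decomposition, (W5) and Cauchy's identity for Schur polynomials,
\[
\int_{N\backslash H}W_{i,\xi_0}W^0|\det|^{s-1/2}=\frac1{q^n-1}\sum_\lambda \frac{s_\lambda(t_{\pi_{i,q}})s_\lambda(t_{\sigma_q})}{q^{|\lambda|s}}=\frac{L_q(s,\pi_i\times\sigma)}{q^n-1}.
\]
Here $\lambda$ runs over partitions with at most $n-1$ parts. In the same way
\[
\|W^0\|^2=\sum_\lambda|s_\lambda(t_{\sigma_q})|^2q^{-|\lambda|}=L_q(1,\sigma,\Ad),
\]
which with (W4) gives the formula for $\|\phi_0\|^2$. We also obtain
\[
\langle T_2\mathbf 1_{\xi_0},T_1\mathbf 1_{\xi_0}\rangle=(q^n-1)^{-2}\|W^0\|^{-2}.
\]

Both $T_i$ factor through the orthogonal projection to the space of functions on which $\F_q^\times$ acts by the central character of $\sigma_q$. Since this character is non-trivial, that space is irreducible under $H(\F_q)$, by Mackey's criterion. So $T_1^*T_2$ is a scalar on it. The $q-1$ dilates of $E$ are mutually orthogonal, as are those of $\mathbf 1_{\xi_0}$. The projections of these two functions therefore have squared norms $q^n/(q-1)$ and $1/(q-1)$. Hence $\langle T_2E,T_1E\rangle=q^n\langle T_2\mathbf 1_{\xi_0},T_1\mathbf 1_{\xi_0}\rangle$, as required.
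\end{proof}

Under the hypothesis of Theorem~\ref{thm2} the function $\Psi_1$ is cuspidal. Summing over $W'$ and $\sigma$, we obtain the absolutely convergent expansion
\begin{equation}\label{parseval}
\langle(1-\Pi_0)\Psi_1,\Psi_2\rangle=\frac{\zeta_q(1)}{q^n-1}\sum_{\sigma\in\mathcal F(q)}\frac{\Lambda(\frac12,\pi_1\times\sigma)\overline{\Lambda(\frac12,\pi_2\times\sigma)}}{L^S(1,\sigma,\Ad)}\,\mathcal H(\sigma).
\end{equation}
The next three sections evaluate the left side. They use neither the condition at $\ell$ nor $\mathrm O(n)$-finiteness.

\section{Torsion points}

\subsection{Coordinates}
Choose an integer $D$, composed of primes in $S$, such that the $\varphi_i$ are fixed by the principal congruence subgroup $K(D)\subset G(\widehat\Z)$. Let $K'$ be the group of $\kappa\in H(\widehat\Z)$ with $\kappa\equiv1\pmod D$ and $\kappa e_n\equiv e_n\pmod q$. Consider the probability spaces
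\[
X=\R_{>0}G(\Q)\backslash G(\A)/K(D),\qquad \cY=[H]/K'.
\]
By strong approximation, the determinant divides each into components of equal mass indexed by $(\Z/D\Z)^\times$. The components are congruence quotients of $\SL_{n+1}(\R)$ and of $\SL_n(\R)$ respectively. The space $X$ does not depend on $q$, and cusp forms have mean zero on each of its components. For $y>0$ the map
\[
p_y:\cY\to X,\qquad p_y(h)=hz_yu_q,
\]
is well defined, commutes with $\SL_n(\R)$, and respects the indexing of components.

Let $\mathfrak F$ be a fundamental domain for $\SL_n(\Z)\backslash\SL_n(\R)$ inside a Siegel set, so that $[H]\cong\mathfrak F\times H(\widehat\Z)$. Give $\mathfrak B=\mathfrak F\times H(\Z/D\Z)$ its uniform probability measure. For $b=(h,\kappa)\in\mathfrak B$ write $\|b\|=\|h\|$. Integration over the Siegel set gives
\begin{equation}\label{tail}
\mathrm{vol}\{b:\|b\|>T\}\ll T^{-c}.
\end{equation}
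For $x\in\T=\R^n/\Z^n$ put
\[
P_y(b,x)=u(Dx)hz_y\kappa\in X,
\]
with $u(Dx)$ at the real place and $\kappa$ lifted to $H(\widehat\Z)$. Then, for $x'\in\R^n$,
\begin{equation}\label{shift}
P_y(b,x+x')=P_y(b,x)\,u(yDh^{-1}x').
\end{equation}

To a point $h\kappa\in\mathfrak F\times H(\widehat\Z)$ we attach the coordinates $b=(h,\kappa\bmod D)$ and $m=-\overline D\kappa e_n\bmod q$. This identifies $\cY$ with $\mathfrak B\times(\F_q^n\smallsetminus\{0\})$ as a probability space. A scalar $a\in\Z_q^\times$ acts by $(b,m)\mapsto(b,am)$. Multiplying on the left by the rational matrix $u(Dm/q)$, we see that
\begin{equation}\label{torsion}
p_y(b,m)=P_y(b,m/q).
\end{equation}

The rows of $u(Dx)hz_y$ span a lattice which, scaled to covolume one, contains a vector of length $y^{n/(n+1)}$. Cusp forms decay rapidly, so for a cusp form $\varphi$ on $X$ there is a least number $\cN(\varphi)$ such that
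\[
\|\varphi\|_d,\ \|\tilde\varphi\|_d\le\cN(\varphi),\qquad |\varphi\circ P_y|,\ |\tilde\varphi\circ P_y|\le\cN(\varphi)\min(1,y)\quad\text{for all }y>0.
\]
The image of $P_y$ is stable under $\SL_n(\R)$, and so
\begin{equation}\label{Ng}
\cN(g\varphi)\ll\|g\|^C\cN(\varphi)\qquad(g\in\SL_n(\R)).
\end{equation}
Until the end of Section~\ref{sec:Iq} we scale so that $\cN(\varphi_i)\le1$. Implied constants there depend only on $n$ and $D$. Define
\begin{align*}
I_q(y_1,y_2)&=\int_\cY(\varphi_1\circ p_{y_1})\,\overline{(\varphi_2\circ p_{y_2})},\\
I(y_1,y_2)&=\int_{\mathfrak B\times\T}(\varphi_1\circ P_{y_1})\,\overline{(\varphi_2\circ P_{y_2})}.
\end{align*}
In classical terms, $I_q(y_1,y_2)$ is the contribution of two Dirichlet polynomials of lengths $y_1^n$ and $y_2^n$, and $I(y_1,y_2)$ is its diagonal part.

\subsection{Functional equation}
Put
\[
Q=q^{1+1/n},\qquad\text{so that}\quad q\le Q\le q^{3/2}.
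\]

\begin{lemma}\label{lem:fe}
There are measure-preserving bijections $h\mapsto h^*$ of $[H]$ and $\jmath$ of $X$ such that
\[
p_y(h)=\jmath\big(p_{Q/y}(h^*)\big)\qquad(y>0).
\]
They satisfy $(ha)^*=h^*a^{-1}$ for scalars $a\in\Z_q^\times$, $\|F\circ\jmath\|_d\ll\|F\|_d$, and $\varphi_i\circ\jmath=\omega_{i,q}(q)\tilde\varphi_i$.
\end{lemma}

\begin{proof}
In the lower right $2\times2$ block we have
\[
\begin{pmatrix}1&0\\-1/q&1\end{pmatrix}=\begin{pmatrix}q&0\\0&-1/q\end{pmatrix}\begin{pmatrix}1&1/q\\0&1\end{pmatrix}\begin{pmatrix}0&1\\1&-q\end{pmatrix}.
\]
Hence $u_q^\iota\in\zeta t_qu_qG(\Z_q)$, where $\zeta\in G(\Q_q)$ is the scalar $-1/q$ and $t_q=-\diag(q,\dots,q,q^2)\in H(\Q_q)$. Since $|\det t_q|_q=q^{-n-1}=\det z_Q$, the element $t_qz_Q^{-1}$ lies in $H(\A)^1$. Take $h^*=h^\iota t_qz_Q^{-1}$ and $\jmath(x)=(\zeta x)^\iota$.
\end{proof}

It follows that
\begin{equation}\label{decay}
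|\varphi_i\circ p_y|\le\min(1,y,Q/y),
\end{equation}
and that $I_q(y_1,y_2)=\varepsilon_q\widetilde I_q(Q/y_1,Q/y_2)$. Therefore
\begin{equation}\label{afe}
\langle\Psi_1,\Psi_2\rangle=\iint_{y_1y_2\le Q}\big(I_q+\varepsilon_q\widetilde I_q\big)(y_1,y_2)\dx y_1\dx y_2 .
\end{equation}

\subsection{Equidistribution}
We fix $\eta=1/(16(n+1))$.

\begin{lemma}\label{lem:equi}
Let $F,F_1,F_2$ be smooth functions on $X$.

\textup{(a)} For $y\geq1$ we have $\int_{\mathfrak B\times\T}F\circ P_y=\int_XF+O(y^{-c}\|F\|_d)$.

\textup{(b)} For $y_1,y_2\le q^{9/10}$ we have
\[
\int_\cY(F_1\circ p_{y_1})(F_2\circ p_{y_2})=\int_{\mathfrak B\times\T}(F_1\circ P_{y_1})(F_2\circ P_{y_2})+O(q^{-c}\|F_1\|_d\|F_2\|_d).
\]

\textup{(c)} For $q^\eta\le y\le Qq^{-\eta}$ we have $\int_\cY F\circ p_y=\int_XF+O(q^{-c}\|F\|_d)$.
\end{lemma}

\begin{proof}
We may assume that all the norms are at most one.

(a) We use Margulis's thickening argument, as in \cite{KM}. First let $b=(1,\kappa)$. Take a smooth probability density on the parabolic subgroup of $\SL_{n+1}(\R)$ opposite to $U$, given by a bump function of width $\rho$ at the identity. Push its product with $\mathrm dx$ forward under $(x,g)\mapsto P_1(b,x)g$. The result has a smooth density $f$ on one component of $X$, with $\|f\|_d\ll\rho^{-C}$. For $g$ in the support we have $z_y^{-1}gz_y=1+O(\rho)$. Hence
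\[
\int_\T F(P_y(b,x))\dd x=\int(z_yF)f+O(\rho).
\]
On $X$ the element $z_y$ acts as a matrix in $\SL_{n+1}(\R)$ of norm $y^{n/(n+1)}$. By Lemma~\ref{lem:gap} the last integral is the mean of $F$ on the component, plus $O(y^{-c}\rho^{-C})$. Taking $\rho$ to be a small negative power of $y$ gives a total error $O(y^{-c})$. For general $b=(h,\kappa)$ we apply this to $hF$, and the error is $O(\min(1,\|b\|^Cy^{-c}))$. Now integrate over $b$ using \eqref{tail}.

(b) By \eqref{tail} we may assume $\|b\|\le q^{1/20}$. By \eqref{shift} the integrand on the right then has Lipschitz constant $O(q^{19/20})$ in $x$. By \eqref{torsion} the left side is its Riemann sum of mesh $1/q$ with one point omitted.

(c) If $y\le\sqrt Q$, this follows from (a) and (b). Otherwise apply that case to $F\circ\jmath$ and $Q/y$.
\end{proof}

\subsection{Trivial nebentypus}

\begin{lemma}\label{lem:trivial}
We have $\langle\Pi_0\Psi_1,\Psi_2\rangle\ll q^{-c}$.
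\end{lemma}

\begin{proof}
By \eqref{decay} it suffices to show that $\Pi_0(\varphi_1\circ p_y)$ has $L^2$-norm $O(q^{-c})$ for every $y$. By Lemma~\ref{lem:fe} we may assume $y\le\sqrt Q\le q^{3/4}$, after replacing $\varphi_1$ by $\tilde\varphi_1$ if necessary. By \eqref{tail} we may assume $\|b\|\le q^{1/100}$.

The function $\varphi_1(P_y(b,\cdot))$ on $\T$ has mean zero by cuspidality, and has Lipschitz constant $O(q^{19/25})$. So it differs by $O(q^{-1/25}\log q)$ from its Fej\'er mean $f$ of degree $\lfloor q^{4/5}\rfloor$ in each variable. By orthogonality,
\[
\frac1{q^n}\sum_{m\in\F_q^n}\Big|\frac1{q-1}\sum_{a\in\F_q^\times}f(am/q)\Big|^2=\frac1{q-1}\sum_{a\in\F_q^\times}\ \sum_{\xi'\equiv a\xi\,(q)}\hat f(\xi)\overline{\hat f(\xi')}.
\]
Each frequency $\xi$ of $f$ has a coordinate that is non-zero modulo $q$. The same coordinate of $\xi'$ determines $a$, and hence $\xi'$. So each $\xi$ occurs in $O(q^{4/5})$ terms, and likewise each $\xi'$. The sum is therefore $\ll q^{-1/5}\sum|\hat f(\xi)|^2\le q^{-1/5}$.
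\end{proof}

\section{The diagonal}

\begin{lemma}\label{lem:diag}
If $y_2\geq\max(1,y_1)$, then
\begin{equation}\label{Ismall}
I(y_1,y_2)\ll\big(y_2/\max(1,y_1)\big)^{-c}.
\end{equation}
Moreover
\[
\iint_{y_1y_2\le Q}I(y_1,y_2)\dx y_1\dx y_2=\Res_{s=0}\frac{q^{(n+1)s/2}}{s}\cD(s)+O(q^{-c}).
\]
\end{lemma}

\begin{proof}
In the integral defining $I$, translate $x$ by $jhe_1/(Dy_2)$ and average over $0\le j<B$. By \eqref{shift} this replaces $\varphi_2$ by $M_{\nu,B}\varphi_2$ with $\nu=E_{1,n+1}$, and it changes the first factor by $O(By_1/y_2)$. Cauchy's inequality, Lemma~\ref{lem:equi}(a) and \eqref{avg} give
\[
I(y_1,y_2)\ll By_1/y_2+(B^{-c}+B^Cy_2^{-c})^{1/2}.
\]
Taking $B$ to be a small power of $y_2/\max(1,y_1)$ proves \eqref{Ismall}. The same bound holds with the indices exchanged.

Put $\mathcal I(y)=2\int_0^\infty I(yt,y/t)\dx t$ and $\tau=\max(t,1/t)$. For $y\le1$ the integrand is at most $y/\tau$ in absolute value, so $\mathcal I(y)\ll y$. For $y\geq1$ it is $O(\tau^{-c})$ by \eqref{Ismall}, and Lemma~\ref{lem:equi}(a) gives
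\[
I(yt,y/t)=\int_X(z_t\varphi_1)\overline{(z_t^{-1}\varphi_2)}+O(y^{-c}\tau^C).
\]
The integral on the right is also $O(\tau^{-c})$. Splitting the $t$-integral where $\tau$ is a small power of $y$, we get $\mathcal I(y)=\mathcal I_\infty+O(y^{-c})$ for a constant $\mathcal I_\infty$. Consequently the Mellin transform
\[
\int_0^\infty\mathcal I(y)y^{-ns}\dx y=\iint I(y_1,y_2)(y_1y_2)^{-ns/2}\dx y_1\dx y_2\qquad(0<\mathrm{Re}\,s<1/n)
\]
continues to a neighbourhood of $0$ as $\mathcal I_\infty/(ns)+\mathcal I_0+O(s)$, where $\mathcal I_0=\int_0^\infty(\mathcal I(y)-\mathcal I_\infty\mathbf 1_{y\geq1})\dx y$. The integral in the statement is
\[
\int_0^{\sqrt Q}\mathcal I(y)\dx y=\tfrac12\mathcal I_\infty\log Q+\mathcal I_0+O(q^{-c}).
\]
Since $Q^n=q^{n+1}$, it remains to show that the Mellin transform is $\cD(s)$.

Integration over $\mathfrak B\times\T$ is the same as integration over $[H]$ and $U(\Q)\backslash U(\A)$. Inserting the expansion $\varphi_1(g)=\sum_{\gamma\in N(\Q)\backslash H(\Q)}W_1(\gamma g)$ and unfolding, we find
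\[
I(y_1,y_2)=\int_{N(\A)\backslash H(\A)^1}W_1(hz_{y_1})\overline{W_2(hz_{y_2})}\dd h .
\]
Write $h=h_\infty z_th_{\mathrm{fin}}$ with $h_\infty\in H(\R)^1$ and $t^n=|\det h_{\mathrm{fin}}|$, and replace $y_i$ by $y_i/t$. The Mellin transform becomes the product of the integrals \eqref{Dv} over all places. This is absolutely convergent, by (W2), Cauchy's inequality and the convergence of $L^S(1+s,\pi_i\times\tilde\pi_i)$ for $\mathrm{Re}\,s>0$. For $p\notin S$, (W5) and Cauchy's identity give
\[
\cD_p(s)=\sum_{\lambda}\frac{s_\lambda(t_{\pi_{1,p}})\overline{s_\lambda(t_{\pi_{2,p}})}}{p^{|\lambda|(1+s)}}=\frac{L_p(1+s,\pi_1\times\tilde\pi_2)}{L_p((n+1)(1+s),\omega_1\overline\omega_2)},
\]
where $\lambda$ runs over partitions with at most $n$ parts. This agrees with \eqref{Ddef}.
\end{proof}

\section{Analysis of $I_q(y_1,y_2)$}\label{sec:Iq}

In this section we prove that
\begin{equation}\label{goal}
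I_q(y_1,y_2)=I(y_1,y_2)+O(q^{-c})\qquad\text{whenever } y_1y_2\le Q.
\end{equation}
By symmetry we may assume $y_1\le y_2$. There are three ranges.

\subsection{Small $y_2$: $y_2\le q^{9/10}$}
Here \eqref{goal} is Lemma~\ref{lem:equi}(b). Outside this range we have $y_1\le q^{3/5}$, so that $I(y_1,y_2)\ll q^{-c}$ by \eqref{Ismall}. In the other two ranges we must therefore show that $I_q$ is small.

\subsection{Large $y_2$: $y_2\geq Qq^{-\eta}$}
After the functional equation both sums are very short, and Weil's bound suffices.

\begin{lemma}\label{lem:weil}
If $y_2\geq Qq^{-\eta}$ and $y_1y_2\le Q$, then $I_q(y_1,y_2)\ll q^{-c}$.
\end{lemma}

\begin{proof}
Both $y_1$ and $Q/y_2$ are at most $q^\eta$. For $h\in[H]$ let $(b,m)$ and $(b^*,m^*)$ be the coordinates of $h$ and $h^*$. Put $f=\varphi_1(P_{y_1}(b,\cdot))$ and $f^*=\tilde\varphi_2(P_{Q/y_2}(b^*,\cdot))$. We apply Lemma~\ref{lem:fe} to the second factor, replace $h$ by $ha$, and average over $a\in\Z_q^\times$. This gives
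\[
|I_q(y_1,y_2)|\le\int_{[H]}\Big|\frac1{q-1}\sum_{a\in\F_q^\times}f(am/q)\overline{f^*(\bar am^*/q)}\Big|\dd h .
\]
The map $h\mapsto h^*$ preserves measure, so by \eqref{tail} we may restrict to $\|b\|,\|b^*\|\le q^\eta$. By \eqref{shift} the derivatives of $f$ and $f^*$ of order $n+1$ are then $\ll q^{2\eta(n+1)}=q^{1/8}$. So their Fourier coefficients at $\xi\neq0$ are $O(q^{1/8}|\xi|^{-n-1})$. The coefficients at $\xi=0$ vanish by cuspidality.

For each pair of frequencies $\xi,\xi^*$, the sum over $a$ is a Kloosterman sum modulo $q$ with arguments $\xi\cdot m$ and $-\xi^*\cdot m^*$. By Weil's bound the integrand is
\[
\ll q^{1/4}\sum_{\xi\in\Z^n\smallsetminus\{0\}}|\xi|^{-n-1}\big(q^{-1/2}+\mathbf 1_{q\mid\xi\cdot m}\big).
\]
If $\xi\not\equiv0\pmod q$, the proportion of non-zero $m$ with $q\mid\xi\cdot m$ is at most $1/q$. The remaining $\xi$ contribute $O(q^{-n-1})$ to the sum. The integral of this majorant is therefore $O(q^{-1/4})$.
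\end{proof}

\subsection{Intermediate $y_2$: $q^{9/10}\le y_2\le Qq^{-\eta}$}

\begin{lemma}\label{lem:key}
If $q^{9/10}\le y_2\le Qq^{-\eta}$ and $y_1y_2\le Q$, then $I_q(y_1,y_2)\ll q^{-c}$.
\end{lemma}

\begin{proof}
We work on one component of $\cY$, with its probability measure $\mu$. Put
\[
y_3=q^{4/5},\qquad \rho=q^{-1/(10(n+2))},\qquad R=\rho^{-1/4},\qquad B=\lceil q^\beta\rceil,
\]
where $\beta>0$ is sufficiently small in terms of $n$. Until the last line of the proof, the constants $c$ and $C$ do not depend on $\beta$. We abbreviate $p_{y_j}$ to $p_j$. For $g\in\SL_{n+1}(\R)$ let
\[
f_g(\alpha)=\varphi_1(p_1(\alpha))\,\overline{\varphi_2(p_2(\alpha)g)},\qquad \mathcal C(g)=\int f_g\dd\mu .
\]
We must bound $\mathcal C(1)$.

\medskip
\noindent\emph{Step 1: typical points.}
Let $A_g(\alpha)=R^{-1}\int_0^Rf_g(\alpha v_t)\dd t$. The maps $p_j$ commute with $\SL_n(\R)$, so $\|f_g\|_d\ll\|g\|^C$. Lemma~\ref{lem:gap}, which is uniform in $q$, gives
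\[
\int|A_g-\mathcal C(g)|^2\dd\mu\ll\|g\|^CR^{-c}.
\]
The ball $\|g\|\le B^3$ is covered by $O(B^C)$ sets $\{g'\exp(w):|w|\le B^{-2}\}$ with centres $g'$ in the ball. On each of them $f_g=f_{g'}+O(B^{-2})$ pointwise. We apply Chebyshev's inequality at each centre. Outside a set of $\alpha$ of measure $O(B^CR^{-c})$, we obtain
\begin{equation}\label{typical}
A_g(\alpha)=\mathcal C(g)+O(B^{-2})\qquad\text{for all }\|g\|\le B^3 .
\end{equation}
Call such $\alpha$ \emph{typical}. For small $\beta$ the exceptional set has measure at most a negative power of $q$.

\medskip
\noindent\emph{Step 2: two nearby points.}
Let $\Omega\subset X$ be a large fixed compact set, and let $C_0$ be a large fixed number. Call $\alpha=(b,m)$ \emph{good} if
\begin{itemize}
\item[(i)] $\alpha g_0a_T$ is typical for every $g_0\in\mathcal G$ and every power of two $1\le T\le q$;
\item[(ii)] $p_2(\alpha)$ and $p_3(\alpha)$ lie in $\Omega$;
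\item[(iii)] $\|b\|\le C_0$.
\end{itemize}
Each condition fails on a set of measure at most $1/6$. For (i) this holds because $\mu$ is invariant and there are $O(\log q)$ pairs $(g_0,T)$. For (ii) apply Lemma~\ref{lem:equi}(c) at $y_2$ and $y_3$ to a fixed compactly supported function. For (iii) use \eqref{tail}. Hence there is $b=(h,\kappa)$ for which at least half of the points $(b,m)$ are good.

Represent $m$ by an integer vector in $[0,q)^n$, and cover this box by $O(q^{9n/10})$ cubes of side $q^{1/10}$. One cube contains $\gg q^{n/10}$ good values of $m$. Their images under $p_2$ lie in $\Omega$, and $\dim X=n(n+2)$. By the pigeonhole principle there are good points $\alpha=(b,m)$ and $\alpha'=(b,m')$, with $m\ne m'$ in this cube, such that
\begin{equation}\label{close}
p_2(\alpha')=p_2(\alpha)\exp(w),\qquad w\in\mathfrak g,\quad|w|\ll\rho .
\end{equation}
Put $x=Dh^{-1}(m'-m)/q$. By (iii), \eqref{shift} and \eqref{torsion},
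\begin{equation}\label{exact}
p_j(\alpha')=p_j(\alpha)\,u(y_jx)\quad(j=1,2,3),\qquad q^{-1}\ll|x|\ll q^{-9/10}.
\end{equation}

\medskip
\noindent\emph{Step 3: a lower bound for the displacement.}
Let $r=y_2/y_3$, so that $q^{1/10}\le r\le q^{7/10}$. We claim that
\begin{equation}\label{sep}
|w_{\mathfrak r}|\gg1/r .
\end{equation}
Since $p_3=p_2z_r^{-1}$, the relations \eqref{close} and \eqref{exact} give
\[
p_3(\alpha)\exp(\Ad(z_r)w)=p_3(\alpha')=p_3(\alpha)\,u(y_3x).
\]
Here $|y_3x|\ll q^{-1/10}$. Also $\Ad(z_r)$ fixes $\mathfrak z$ and has eigenvalues $1,r^{\pm1}$, so that $|\Ad(z_r)w|\ll\rho+r|w_{\mathfrak r}|$.

Suppose that $r|w_{\mathfrak r}|$ is less than a sufficiently small fixed constant, since otherwise \eqref{sep} holds. Then both displacements are smaller than the injectivity radius of $\Omega$. As $p_3(\alpha)\in\Omega$, they are equal: $\Ad(z_r)w=\log u(y_3x)$. Hence $w=\log u(y_2x)$ lies in $\mathfrak r$, and $|w|\gg y_2/q\geq q^{-1/10}\geq1/r$. This proves \eqref{sep}.

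\medskip
\noindent\emph{Step 4: shearing.}
Apply Lemma~\ref{lem:expand} to $w$, obtaining $g_0$, $T$ and $\nu$. By \eqref{sep} we have $T\ll r$, so $T\le q$. Therefore $\gamma=\alpha g_0a_T$ and $\gamma'=\alpha'g_0a_T$ are both typical. In the first factor they differ by $u((g_0a_T)^{-1}y_1x)$, and
\[
|(g_0a_T)^{-1}y_1x|\ll ry_1|x|\ll y_1y_2\,q^{-17/10}\le q^{-1/5}\le\rho .
\]
In the second factor they differ by $\exp(\nu+O(\rho))$. Conjugation by $v_t$ with $0\le t\le R$ fixes $\nu$ and multiplies the errors by $O(R^2)$. Since $R^2\rho=\rho^{1/2}$, we get
\begin{align*}
p_1(\gamma'v_t)&=p_1(\gamma v_t)\exp(O(\rho^{1/2})),\\
p_2(\gamma'v_t)&=p_2(\gamma v_t)\exp(\nu)\exp(O(\rho^{1/2})).
\end{align*}
Consequently $A_g(\gamma')=A_{\exp(\nu)g}(\gamma)+O(\|g\|^2\rho^{1/2})$.

Take $g=\exp(j\nu)$ with $0\le j<B$. Both $g$ and $\exp(\nu)g$ have norm $O(B^2)$, so \eqref{typical} applies to both sides. For small $\beta$ we conclude that
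\[
\mathcal C(\exp(j\nu))=\mathcal C(\exp((j+1)\nu))+O(B^{-2}).
\]

\medskip
\noindent\emph{Step 5: cancellation.}
It follows that $\mathcal C(1)=\mathcal C(\exp(j\nu))+O(B^{-1})$ for $0\le j<B$. Averaging over $j$,
\[
\mathcal C(1)=\int(\varphi_1\circ p_1)\,\overline{(M_{\nu,B}\varphi_2)\circ p_2}\dd\mu+O(B^{-1}).
\]
By Cauchy's inequality, Lemma~\ref{lem:equi}(c) and \eqref{avg},
\[
\mathcal C(1)\ll(B^{-c}+B^Cq^{-c})^{1/2}+B^{-1}.
\]
Once $\beta$ is fixed and small enough, this is bounded by a negative power of $q$.
\end{proof}

This completes the proof of \eqref{goal}.

\section{Conclusion}

Both $I_q$ and $I$ are bounded by $\min(1,y_1)\min(1,y_2)$. We take the geometric mean of this bound and \eqref{goal}, and integrate:
\[
\iint_{y_1y_2\le Q}|I_q-I|\dx y_1\dx y_2\ll q^{-c}(\log q)^2 .
\]
The same holds for $\widetilde I_q-\widetilde I$. Now insert Lemma~\ref{lem:diag} into \eqref{afe}, apply Lemma~\ref{lem:trivial}, and undo the scaling of the $\varphi_i$. We obtain
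\begin{equation}\label{period}
\langle(1-\Pi_0)\Psi_1,\Psi_2\rangle=\Res_{s=0}\frac{q^{(n+1)s/2}}{s}\big(\cD(s)+\varepsilon_q\widetilde\cD(s)\big)+O_{n,D}\big(q^{-c}\cN(\varphi_1)\cN(\varphi_2)\big).
\end{equation}
The main term is $O(\log q)$, and $\zeta_q(1)/(q^n-1)=q^{-n}(1+O(1/q))$. So \eqref{parseval} and \eqref{period} prove Theorem~\ref{thm2}.

\subsection{Proof of Theorem~\ref{thm1}}
Take $n=2$, $S=\{\infty\}$ and $D=1$, so that $\varepsilon_q=1$. We allow $\pi_1=\pi_2$. Let $m_k$ be the diagonal matrix coefficient of a unit lowest weight vector in the holomorphic discrete series of $\SL_2(\R)$ of weight $k$. Let $d_k$ be the formal degree. We have $m_k(g)\ll\|g\|^{-k}$, and the ball $\|g\|\le T$ has volume $O(T^2)$. As $k\geq3$,
\begin{equation}\label{integrable}
\int_{\SL_2(\R)}|m_k(g)|\,\|g\|^{1/2}\dd g<\infty .
\end{equation}
In any unitary representation, $\mathcal P=d_k\int\overline{m_k(g)}\,g\dd g$ is the orthogonal projection onto the lowest weight vectors of weight $k$.

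Apply \eqref{period} to $g\varphi_1$ and $\varphi_2$. By \eqref{Ng} the error is $O(q^{-c}\|g\|^C)$. It is also $O((\log q)^2)$ uniformly in $g$. Indeed the left side is bounded by $\|\Psi_1\|\|\Psi_2\|$, and in the main term $g$ enters only through its unitary action in $\cD_\infty$ and $\widetilde\cD_\infty$. So the error is $O(q^{-c}\|g\|^{1/2})$ with a smaller $c$. By \eqref{integrable} we may integrate against $d_k\overline{m_k(g)}$. Thus \eqref{period} holds with $\mathcal P$ inserted on both sides and with error $O(q^{-c})$. In the dual term $g$ acts as $g^\iota$. This is conjugate to $g$ under $\mathrm{SO}(2)$, so we obtain the same operator $\mathcal P$ there.

\smallskip
\emph{The main term.} On $L^2(N(\R)\backslash H(\R)^1,\ee_\infty)$ the range of $\mathcal P$ is spanned by one function $w_k$. In Iwasawa coordinates it equals $y^{k/2}e^{2\pi i(x+iy)}e^{ik\vartheta}$ on $\SL_2(\R)$, and it vanishes on the other component. Put $J_i(s)=\langle W_i^{(s)},w_k\rangle$. By (W1) we may choose $W_{i,\infty}$ with $J_i(0)\ne0$. Inserting $\mathcal P$ replaces $\cD_\infty(s)$ by
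\[
J_1(s)\overline{J_2(\bar s)}/\|w_k\|^2,
\]
and similarly for the dual term. Now $J_i(s)$ is the local Rankin--Selberg integral of $W_{i,\infty}$ and $\overline{w}_k$ at the point $(1+s)/2$. The local functional equation \cite{Co} reads
\[
\widetilde J_i(s)=\epsilon_k\,\frac{\Gamma_{\tilde\pi_i}(\frac{1+s}2)}{\Gamma_{\pi_i}(\frac{1-s}2)}\,J_i(-s),
\]
where $|\epsilon_k|=1$ and $\epsilon_k$ depends only on $k$.

\smallskip
\emph{The spectral side.} The function $(1-\Pi_0)\mathcal P\Psi_1$ lies in the span of the holomorphic cusp forms of weight $k$. We expand it by Lemma~\ref{lem:parseval} with $W'=\overline{w}_k$. The vectors $\overline{\phi}_0$ that occur are the adelic lifts $\phi_f$ of the newforms $f\in H_k^\star(q,\psi)$ with $\psi\neq1$. The corresponding $\sigma$ is attached to the conjugate newform, and conjugation preserves both the family and the weights. The group $K_1(q)$ has volume $(q^2-1)^{-1}$, and $\Gamma_1(q)\backslash\mathbb H$ covers $\Gamma_0(q)\backslash\mathbb H$ with degree $(q-1)/2$. Hence
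\[
\frac{\|w_k\|^2}{\|\phi_f\|^2}=(q^2-1)\cdot\frac2{q-1}\cdot\frac{\Gamma(k-1)}{(4\pi)^{k-1}\|f\|^2}.
\]
Lemma~\ref{lem:parseval} now gives
\[
\langle(1-\Pi_0)\mathcal P\Psi_1,\Psi_2\rangle=\frac{q^2}{q^2-1}\cdot\frac{J_1(0)\overline{J_2(0)}}{\|w_k\|^2}\,\mathcal S_{\pi_1,\pi_2}(q).
\]

Comparing the two sides, we find
\[
\mathcal S_{\pi_1,\pi_2}(q)=\Res_{s=0}\,q^{3s/2}\,\frac{J(s)L(1+s,\pi_1\times\tilde\pi_2)+J(-s)V(s)L(1+s,\tilde\pi_1\times\pi_2)}{s\,\zeta(3+3s)}+O(q^{-c}),
\]
where
\[
J(s)=\frac{J_1(s)\overline{J_2(\bar s)}}{J_1(0)\overline{J_2(0)}},\qquad V(s)=\frac{\Gamma_{\tilde\pi_1}(\frac{1+s}2)\Gamma_{\pi_2}(\frac{1+s}2)}{\Gamma_{\pi_1}(\frac{1-s}2)\Gamma_{\tilde\pi_2}(\frac{1-s}2)} .
\]
If $\pi_1\not\cong\pi_2$ the pole is simple, and we get the second formula of the theorem. If $\pi_1=\pi_2=\pi$, then $V(0)=1$ and $V'(0)=2\,\mathrm{Re}\,(\Gamma_\pi'/\Gamma_\pi)(1/2)$. The two terms involving $J'(0)$ cancel, and we get the first formula. \qed

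\subsection{Proof of Corollary~\ref{cor}}
As in \cite{JN} we use two auxiliary primes, one to force cuspidality and one to make the main term non-zero. First let $\pi_1\not\cong\pi_2$. By strong multiplicity one there is a prime $\ell'$ with $\pi_{1,\ell'}\not\cong\pi_{2,\ell'}$. Let $S$ contain $\ell'$ and another prime $\ell$.

At $v\in S\smallsetminus\{\ell'\}$ we use (W1) to make $W_{1,v}$ and $W_{2,v}$ restrict to the same non-zero compactly supported function on $H(\Q_v)$. At $\infty$ we take them $\mathrm O(n)$-invariant, with non-negative restriction to the diagonal torus of $H$. At $\ell$ we take a function of the form $\theta w$, where $\theta$ is a truncated supercuspidal matrix coefficient. A non-zero such function exists, because every supercuspidal representation is a quotient of $C_c^\infty(N\backslash H,\ee_\ell)$. Then $W_{1,\ell}$ is $\GL(n)$-cuspidal, and $\cD_v(0)>0$ at all these places.

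At $\ell'$, regard $\cD_{\ell'}(0)$ and $\widetilde\cD_{\ell'}(0)$ as sesquilinear forms in $(W_{1,\ell'},W_{2,\ell'})$. By (W1) both are non-degenerate. The first is invariant under $UH$, and the second under $U^\iota H$. Suppose that the first vanished on every pair on which the second vanishes. By linear algebra they would be proportional. They would then be invariant under the group generated by $UH$ and $U^\iota H$, which is $G(\Q_{\ell'})$. This contradicts $\pi_{1,\ell'}\not\cong\pi_{2,\ell'}$. So we can choose a pair with $\cD_{\ell'}(0)\ne0$ and $\widetilde\cD_{\ell'}(0)=0$.

The values $L^S(1,\pi_1\times\tilde\pi_2)$ and $L^S(1,\tilde\pi_1\times\pi_2)$ are finite and non-zero \cite{JS,Sh}. Hence the main term in Theorem~\ref{thm2} is the non-zero constant $\cD(0)$. If $\pi_1=\pi_2$, we omit $\ell'$ and take $\varphi_1=\varphi_2$. The residues of $\cD$ and $\widetilde\cD$ at $0$ are then positive and non-negative respectively, so the main term is $\gg\log q$.

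In both cases the sum in Theorem~\ref{thm2} has a non-zero term for every large prime $q$. For that $\sigma$ both central values are non-zero. Since $\mathcal H(\sigma)\neq0$, at the primes of $S$ the representation $\sigma$ has vectors fixed by the principal congruence subgroup of level $D$. So its conductor at $S$ is bounded independently of $q$. \qed

\end{document}
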